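\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\kil}{\mathfrak{kill}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
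\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Mmax}{M^{\max}}
\newcommand{\Mreg}{M^{\mathrm{reg}}}

\title{Hyperbolic automorphisms of complete geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Gromov's open-dense orbit theorem links the dynamics of an automorphism group to the local geometry of the structure it preserves.

\begin{theorem}[\cite{gromov}, 3.3.A]
A smooth rigid geometric structure of algebraic type whose automorphism group has a dense orbit is locally homogeneous on some dense open set.
\end{theorem}

This is meant as a first step towards identifying the manifold and the dynamics \cite{dg}. Two further steps are needed. One must pass from the open set to the whole manifold, which Frances did for closed Lorentz $3$-manifolds \cite{frances}. One must then pass from a local model to a global description.

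In higher dimensions, the classical cases where both steps have been carried out are Anosov systems with smooth stable and unstable distributions. These include contact flows \cite{bfl}, five-dimensional flows preserving a pseudo-Riemannian metric \cite{fang}, and the following result of Benoist and Labourie.

\begin{theorem}[\cite{bl}]\label{thm.bl}
Let $f$ be a topologically transitive Anosov diffeomorphism of a closed manifold, preserving a smooth affine connection. If its stable and unstable distributions are $C^\infty$, then $f$ is smoothly conjugate to an affine map of an infranilmanifold.
\end{theorem}

An \emph{infranilmanifold} is a quotient $\Gamma\backslash N$, where $N$ is a simply connected nilpotent Lie group, $\Gamma\subset N\rtimes\operatorname{Aut}(N)$ acts freely, and $\Gamma\cap N$ is a lattice of $N$ with finite index in $\Gamma$. Its \emph{affine maps} are those induced by elements of $N\rtimes\operatorname{Aut}(N)$.

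The smoothness assumption allows one to make the two distributions part of the geometric structure. In general they are only H\"older continuous, and local automorphisms of the connection have no reason to preserve them. This leaves a long-standing problem; see \cite{dg,feres} for background.

\begin{question}\label{q.main}
Does Theorem \ref{thm.bl} hold with no assumption on the stable and unstable distributions?
\end{question}

\subsection{Diffeomorphisms with nonzero Lyapunov exponents}

Our main result is a positive answer for complete connections and volume-preserving maps. Uniform hyperbolicity and transitivity turn out to be unnecessary too. Manifolds are connected and, unless otherwise stated, all objects are $C^\infty$.

\begin{thmx}\label{thm.A}
Let $f$ be a diffeomorphism of a closed manifold $M$, preserving a smooth volume. The following are equivalent.
\begin{enumerate}
\item $f$ preserves a complete affine connection, and its Lyapunov exponents are nonzero almost everywhere.
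\item $f$ preserves a complete affine connection, and its hyperbolic periodic points are dense.
\item $f$ is smoothly conjugate to an affine Anosov map of an infranilmanifold.
\end{enumerate}
\end{thmx}

For a pseudo-Riemannian metric the volume is automatically invariant, and completeness is needed for only one type of geodesic.

\begin{thmx}\label{thm.B}
Let $M$ be a closed pseudo-Riemannian manifold, of any dimension and any indefinite signature, which is lightlike, timelike or spacelike complete. Assume that an isometry $f$ has nonzero Lyapunov exponents almost everywhere. If the metric is real-analytic, assume this only on a set of positive volume.

Then $M$ is an infranilmanifold $\Gamma\backslash N$, the metric comes from a left-invariant metric on $N$, all isometries are affine maps, and $f$ is Anosov.
\end{thmx}

\subsection{Weakly complete connections}

Both theorems come from a single statement. Let $P\subset\GL(n,\RR)$ be a real algebraic group on which $|\det|=1$. A \emph{$P$-connection} on an $n$-manifold $M$ is a principal $P$-subbundle $\hat M$ of the frame bundle, together with a principal connection. It determines a volume density $\mu$. Each $v\in\RR^n$ defines a horizontal vector field $B_v$ on $\hat M$, whose orbits project to geodesics.

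\begin{definition}
A $P$-connection is \emph{weakly complete} if the vectors $v$ for which $B_v$ is complete span $\RR^n$.
\end{definition}

A fixed point is \emph{hyperbolic} if the derivative there has no eigenvalue of modulus one.

\begin{thmx}\label{thm.C}
Let $M$ be a closed manifold with a weakly complete $P$-connection. Let $F$ be the set of points which are hyperbolic fixed points of some automorphism. Assume either that $F$ is dense, or that the structure is real-analytic and $\overline F$ has positive volume.

Then there is a simply connected nilpotent group $N$ of automorphisms of the universal cover of $M$ such that:
\begin{enumerate}
\item $N$ acts simply transitively;
\item $N\cap\pi_1(M)$ is a lattice of $N$ and has finite index in $\pi_1(M)$;
\item $N$ is normalized by all lifts of automorphisms of $M$.
\end{enumerate}
Thus $M$ is an infranilmanifold, its automorphisms are affine maps, and those having a hyperbolic periodic point are Anosov.
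\end{thmx}

An Anosov diffeomorphism with smooth distributions which preserves a volume and a connection also preserves a weakly complete $P$-connection (Remark \ref{rk.bl}). So Theorem \ref{thm.C} contains the volume-preserving case of Theorem \ref{thm.bl}.

\subsection{Method and limitations}

A hyperbolic fixed point forces the isotropy group of the local model to contain the centralizer of a maximal split torus. This has two consequences. First, the determinant of the Killing fields cannot tend to zero, so local homogeneity spreads to the whole manifold. Second, many lifts of a single map to the universal cover have isolated fixed points. An analytic map of a closed manifold has only finitely many such points, and this forces the fundamental group to be virtually unipotent. The stable and unstable distributions play no role.

Several ingredients come from earlier work. The passage to the whole manifold uses the rank of the generalized curvature map, as in \cite[Section 3]{frances}. Loxodromic elements of Zariski dense groups were used to eliminate a Levi factor in \cite{bl}. The correspondence between fixed points and twisted conjugacy classes is classical Nielsen theory; see \cite{fn} for such classes in linear groups. Anosov maps of flat affine manifolds are studied in \cite{tsemo}.

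Weak completeness is used only in Lemma \ref{lem.complete}, but we do not know how to remove it. It is a real restriction on closed pseudo-Riemannian manifolds, and is delicate even for flat ones \cite{dgh}. So Question \ref{q.main} is not settled here for incomplete connections. Nor do we decide whether Gromov's open set is the whole manifold for an arbitrary topologically transitive isometry group.

\subsection{Organization of the paper}

Section \ref{sec.killing} collects facts about Killing fields. Section \ref{sec.homog} proves local homogeneity, and Section \ref{sec.model} builds an algebraic model of the universal cover. Section \ref{sec.proofC} contains the fixed point argument and the proof of Theorem \ref{thm.C}. Theorems \ref{thm.A} and \ref{thm.B} are deduced in Section \ref{sec.AB}. A lemma on linear representations is proved in the annex.

\section{Killing fields and hyperbolic fixed points}\label{sec.killing}

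\subsection{The integrability theorem}

The connection form and the soldering form of a $P$-connection add up to a Cartan connection $\omega$ on $\hat M$, with values in $\fe=\Lie(P)\ltimes\RR^n$. A \emph{Killing field} is a vector field whose local flow preserves the structure. In particular it preserves $\mu$. We use the same letter for a Killing field and its lift to $\hat M$, and write $\kil(x)$ for the Lie algebra of germs of Killing fields at $x$.

Along any smooth path in $\hat M$, the function $\omega(Z)$ of a Killing field $Z$ satisfies a linear differential equation whose coefficients are smooth and independent of $Z$. Hence, for a frame $b$ over $x$, the map $Z\mapsto\omega_b(Z)$ embeds $\kil(x)$ linearly into $\fe$. Under this embedding, an automorphism fixing $x$ acts on $\kil(x)$ by the adjoint action of its derivative.

Since $\omega$ trivializes $T\hat M$, the curvature is a $P$-equivariant function $\kappa$ on $\hat M$, and so are its successive derivatives $D^j\kappa$. These functions are constant along Killing fields. The following theorem goes back to Gromov \cite{gromov}. We use the form given in \cite[Theorem 2.2]{frances}, which builds on \cite{melnick,pecastaing}.

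\begin{theorem}\label{thm.int}
There is an integer $r$, depending only on $\dim\fe$, for which $\cK=(\kappa,D\kappa,\dots,D^r\kappa)$ has the following property. If the rank of $d\cK$ is constant near a frame $b$, then every vector of $\ker d_b\cK$ is the value of a local Killing field.
\end{theorem}

The rank of $d\cK$ is constant along the fibers of $\hat M$. Let $\Mmax\subset M$ be the nonempty open set where it is maximal. By Theorem \ref{thm.int}:
\begin{itemize}
\item the algebras $\kil(x)$ form a locally constant sheaf on $\Mmax$;
\item for $x\in\Mmax$, the isotropy subalgebra of $\kil(x)$ is the Lie algebra of the stabilizer of $\cK(b)$ in $P$.
\end{itemize}

For a Lie algebra $\fs$ of vector fields, let $\fs(x)\subset T_xM$ be the space of its values at $x$. We say that $\fs$ is \emph{transitive at $x$} if $\fs(x)=T_xM$. Let $\Mreg$ be the set of points of $\Mmax$ near which the values of the Killing fields span a space of constant dimension. It is open and dense in $\Mmax$. In the analytic case it has full volume in $M$.

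\subsection{Hyperbolic Killing fields}

\begin{definition}
Let $\fs$ be a finite-dimensional Lie algebra of Killing fields. An element $a\in\fs$ is \emph{hyperbolic at $x$} if it vanishes at $x$, its linear part at $x$ is invertible, and $\ad a$ is diagonalizable over $\RR$.
\end{definition}

\begin{lemma}\label{lem.a}
Let $x\in\Mmax$ be a hyperbolic fixed point of an automorphism $g$. There is $a\in\kil(x)$, hyperbolic at $x$, such that $\exp(\ad a)$ is the hyperbolic Jordan component of the action of $g$ on $\kil(x)$.
\end{lemma}

\begin{proof}
Read in a frame $b$ over $x$, the derivative $D_xg$ belongs to the stabilizer of $\cK(b)$, which is a real algebraic group. Write its hyperbolic Jordan component as $e^{\alpha}$, with $\alpha$ diagonalizable over $\RR$. The hypothesis says that $\alpha$ is invertible. The group $\{e^{t\alpha}\}$ lies in the Zariski closure of $\langle D_xg\rangle$, so it fixes $\cK(b)$. It is therefore the derivative of a Killing flow fixing $x$. Everything follows by restricting the adjoint action on $\fe$ to $\kil(x)$.
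\end{proof}

\begin{lemma}\label{lem.open}
If $\fs$ contains an element which is hyperbolic at $x$, and if $\dim\fs(x')$ is constant for $x'$ near $x$, then $\fs$ is transitive at $x$.
\end{lemma}

\begin{proof}
The orbits of $\fs$ foliate a neighborhood of $x$. The linear part of a vector field which is tangent to this foliation and vanishes at $x$ takes its values in $\fs(x)$. For the hyperbolic element, this linear part is onto.
\end{proof}

\section{From hyperbolic points to local homogeneity}\label{sec.homog}

No completeness is assumed in this section. We need the following lemma, proved in the annex. Here $\Int(\fs)$ is the group generated by $\exp(\ad\fs)$.

\begin{lemma}\label{lem.zero}
Let $\fs$ be a real Lie algebra and $\fh$ a subalgebra of codimension $n$. Assume that for some $a\in\fh$, the map $\ad a$ is diagonalizable over $\RR$ and injective on $\fs/\fh$. If $\varphi\in\Lambda^n\fs^*$ is nonzero and $\fh$-invariant, then $0$ is not in the closure of $\Int(\fs)\cdot\varphi$.
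\end{lemma}

It prevents a transitive algebra with a hyperbolic element from degenerating along a path.

\begin{lemma}\label{lem.path}
Let $c:[0,1]\to M$ be a smooth path. Let $\fs$ be a Lie algebra of germs of Killing fields at $c(0)$, containing an element hyperbolic at $c(0)$. Assume that $\fs$ can be continued along $c|_{[0,1)}$ and is transitive at $c(t)$ for all $t<1$. Then the $1$-jets of the elements of $\fs$ at $c(t)$ converge as $t\to1$, and the limit values span $T_{c(1)}M$.
\end{lemma}

\begin{proof}
The jets converge because they solve a linear differential equation with coefficients smooth on $[0,1]$. Orient $TM$ along $c$, and define $\varphi_t\in\Lambda^n\fs^*$, for $t\in[0,1]$, by
$$\varphi_t(Z_1,\dots,Z_n)=\mu\big(Z_1(c(t)),\dots,Z_n(c(t))\big).$$
The form $\varphi_0$ is nonzero. It is invariant under the isotropy algebra at $c(0)$, since Killing fields preserve $\mu$.

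For $t<1$, choose $W_t\in\fs$ depending smoothly on $t$, with $W_t(c(t))=c'(t)$. As $W_t$ preserves $\mu$,
$$\frac{d}{dt}\varphi_t(Z_1,\dots,Z_n)=\sum_i\varphi_t(Z_1,\dots,[W_t,Z_i],\dots,Z_n).$$
So $\varphi_t\in\Int(\fs)\cdot\varphi_0$ for $t<1$. Lemma \ref{lem.zero} gives $\varphi_1\neq0$.
\end{proof}

\begin{proposition}\label{prop.homog}
If $F$ meets $\Mreg$, then $\Mmax=M$, and $\kil(x)$ is transitive at every $x\in M$.
\end{proposition}

\begin{proof}
Let $p\in F\cap\Mreg$. By Lemmas \ref{lem.a} and \ref{lem.open}, $\kil(p)$ is transitive at $p$. Let $\Omega$ be the set of points reached from $p$ by successive local Killing flows. It is an open subset of $\Mmax$, and the Killing algebra is transitive at each of its points.

Suppose that $\Omega\neq M$. Choose a smooth path $c$ with $c(0)=p$, $c([0,1))\subset\Omega$ and $c(1)\notin\Omega$. Continue $\kil(p)$ along $c$. By Lemma \ref{lem.path}, we can choose $W_t\in\kil(p)$ with $W_t(c(t))=c'(t)$, depending continuously on $t$ in the \emph{closed} interval $[0,1]$.

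Let $b_t$ be a path of frames over $c(t)$ solving $b_t'=W_t(b_t)$. In a trivialization of $\hat M$ over $c$, this is a linear equation whose coefficients depend only on the $1$-jet of $W_t$ at $c(t)$. Hence $b_t$ converges to a frame $b_1$ over $c(1)$.

All the functions $D^j\kappa$ are constant along $b_t$. So $d\cK$ has the same rank at $b_1$ as at $b_0$, and $c(1)\in\Mmax$. The continued Killing fields therefore extend to a neighborhood of $c(1)$, where they are transitive by Lemma \ref{lem.path}. The orbit of $c(1)$ under Killing flows is open, so it meets $\Omega$. Thus $c(1)\in\Omega$, a contradiction.
\end{proof}

\section{An algebraic model for the universal cover}\label{sec.model}

From now on we assume the hypotheses of Theorem \ref{thm.C}. In both cases Proposition \ref{prop.homog} applies, and $\overline F$ has positive volume.

Let $X$ be the universal cover of $M$. Every germ of Killing field extends to $X$. We denote by $\fg$ the Lie algebra of Killing fields of $X$, and by $\cG$ the Lie group of automorphisms of $X$. Let $\Gamma=\pi_1(M)\subset\cG$, and let $\Lambda$ be the normalizer of $\Gamma$ in $\cG$. It consists of all lifts of automorphisms of $M$.

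\subsection{The automorphism group}

\begin{lemma}\label{lem.complete}
The elements of $\fg$ are complete. Hence $\cG$ has Lie algebra $\fg$ and acts transitively on $X$.
\end{lemma}

\begin{proof}
This is the argument of \cite[Chapter VI, Theorem 2.4]{kn}. Let $Z\in\fg$, and suppose that its orbit through some frame exists for $|t|<\varepsilon$. The lift of $Z$ commutes with $P$ and with the flows of the complete fields $B_v$. By weak completeness, these generate a group which is transitive on the $P$-bundle over $X$. So all orbits of $Z$ exist for $|t|<\varepsilon$, and $Z$ is complete.
\end{proof}

In particular, $X$ and $M$ are real-analytic manifolds, and $\cG$ acts analytically. Fix $y\in X$, with isotropy algebra $\fh$. By homogeneity and Lemma \ref{lem.a}, $\fh$ contains an element hyperbolic at $y$.

\begin{lemma}\label{lem.alg}
\begin{enumerate}
\item The center of $\fg$ is trivial.
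\item For any real algebraic subgroup $\bS$ of $\GL(\fg)$, the stabilizer of $y$ in $\Ad^{-1}(\bS(\RR))\subset\cG$ has finitely many components.
\item The Lie algebras $\ad\fh$ and $\ad\fg$ are algebraic, and $\ad\fg$ is the Lie algebra of the Zariski closure of $\Ad\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be hyperbolic at $y$. A central Killing field commutes with $a$, so it vanishes at $y$. By transitivity it vanishes everywhere.

Taking derivatives embeds $\cG_y$ into the stabilizer of $\cK(b)$ in $P$, where $b$ is a frame over $y$. These two groups have the same Lie algebra. So $\cG_y$ has finite index in a real algebraic group, and its action on $\fg\subset\fe$ is the restriction of an algebraic representation. This proves (2), and shows that $\ad\fh$ is algebraic. It also shows that $\cG$ has finitely many components.

Since $\ad a$ is bijective on $\fg/\fh$, we have $\fg=[\fg,\fg]+\fh$. The ideal $\ad[\fg,\fg]$ is algebraic \cite[7.9]{borel}, and (3) follows.
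\end{proof}

Let $\bS$ be a connected algebraic $\RR$-subgroup of the Zariski closure of $\Ad\cG$. We use the following notation:
\begin{itemize}
\item $S$ is the identity component of the Lie group $\bS(\RR)$;
\item $\fs\subset\fg$ is the subalgebra such that $\ad\fs=\Lie S$;
\item $\hat S\subset\cG$ is the connected subgroup with Lie algebra $\fs$;
\item $\bH\subset\bS$ is the connected algebraic group with Lie algebra $\ad(\fs\cap\fh)$, and $H=S\cap\bH(\RR)$.
\end{itemize}
Since $X$ is simply connected, Lemma \ref{lem.alg} gives the following.

\begin{fact}\label{fact.model}
Assume that $\fs$ is transitive at every point of $X$. Then $\hat S$ has finite index in $\Ad^{-1}(\bS(\RR))$. The map $\sigma y\mapsto(\Ad\sigma)H$, for $\sigma\in\hat S$, is an equivariant universal covering $X\to S/H$. Its deck transformations are analytic and commute with $\hat S$.
\end{fact}

\subsection{The Zariski closure of the fundamental group}

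Let $\bN$ be the identity component of the Zariski closure of $\Ad\Gamma$. Let $\fn\subset\fg$ and $\hat N\subset\cG$ be associated with it as above. They are normalized by $\Lambda$.

\begin{proposition}\label{prop.trans}
The algebra $\fn$ is transitive at every point of $X$.
\end{proposition}

\begin{proof}
In this proof, $\bS$ is the identity component of the Zariski closure of $\Ad\Lambda$. It contains $\bN$ as a normal subgroup.

The dimension of $\fs(x)$ is maximal outside a proper analytic subset of $X$. Since $\overline F$ has positive volume, we can choose the base point $y$ outside this subset and over a point of $F$. Then $y$ is a hyperbolic fixed point of some $g\in\Lambda$. Let $a$ be given by Lemma \ref{lem.a}. A power of $\Ad g$ lies in $\bS$, so $a\in\fs$. By Lemma \ref{lem.open}, $\fs$ is transitive at $y$. By Lemma \ref{lem.path}, applied in $X$ to paths starting at $y$, it is transitive everywhere.

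By Fact \ref{fact.model}, we may replace $g$ by a power lying in $\hat S$. Moreover
$$\Gamma_0=\Gamma\cap\hat S\cap\Ad^{-1}(\bN(\RR))$$
has finite index in $\Gamma$ and is normalized by $g$. We obtain a $g$-equivariant submersion
$$q:\Gamma_0\backslash X\longrightarrow Q=(\bS/\bH\bN)(\RR).$$

By Poincar\'e recurrence, the $g$-recurrent points are dense in $\Gamma_0\backslash X$. Let $z\in Q$ be the image of such a point, and let $\bC$ be the Zariski closure of $\langle\Ad g\rangle$. This group is abelian, and the orbits of $\bC(\RR)$ in $Q$ are locally closed. So the recurrence of $z$ implies that $\Ad g$ generates a relatively compact subgroup of $\bC(\RR)$ modulo the stabilizer of $z$. Its hyperbolic component is therefore trivial in this quotient, and the group $\{\exp(t\ad a)\}$ fixes $z$.

By density, the flow of $a$ is trivial on the image of $q$, which is open. But its linear part at the image of $y$ is invertible. Thus $\dim Q=0$, that is, $\fs=\fn+(\fs\cap\fh)$. So $\fn$ is transitive at $y$. It is an ideal of $\fs$, hence it is transitive everywhere.
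\end{proof}

\section{Proof of Theorem \ref{thm.C}}\label{sec.proofC}

\subsection{Setting}

Put $\Gamma_1=\Gamma\cap\hat N$. By Proposition \ref{prop.trans} and Fact \ref{fact.model}, it has finite index in $\Gamma$. It is normal in $\Lambda$, and $\Ad\Gamma_1$ is Zariski dense in $\bN$. The manifold $M_1=\Gamma_1\backslash X$ is closed.

Keep $y$, $g$ and $a$ as in the last proof. From now on, $\bS$ denotes the identity component of the Zariski closure of $\bN\cdot\langle\Ad g\rangle$. Then $a\in\fs$ and $\fn\subset\fs$, so Fact \ref{fact.model} applies to this new group. Replacing $g$ by a power, we assume that $g\in\hat S$. The image of $\langle\Gamma_1,g\rangle$ is Zariski dense in $\bS$, and $\bS/\bN$ is abelian.

Write $\cO=S/H$, and let $\Delta$ be the deck group of $X\to\cO$. We let $\hat S$ act on $\cO$ through $\Ad$.

Choose a maximal $\RR$-split torus $\bA$ of $\bS$ whose Lie algebra contains $\ad a$. Choose a Levi decomposition $\bS=\bR\ltimes\bU$ with $\bA\subset\bR$. Let $R$ be the identity component of $\bR(\RR)$, let $U=\bU(\RR)$, and let $\bL$ be the quotient of $\bR$ by its center. As $\bS/\bN$ is abelian, $\bN$ maps onto $\bL$.

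The kernel of $\ad a$ is contained in $\fh$, and centralizers of tori in $\bS$ are connected. This gives the basic inclusion
\begin{equation}\label{eq.central}
Z_{\bS}(\bA)\subset\bH.
\end{equation}

\subsection{Fixed points of regular elements}

An element $x\in\bS$ is \emph{regular} if the eigenvalue $1$ of its adjoint action on $\Lie\bS$ has minimal multiplicity. Regular elements form a nonempty Zariski open set. If $x$ is regular, with semisimple part $x_s$, then $Z_{\bS}(x_s)^0$ is a Cartan subgroup containing $x$ \cite[11.12 and \S12]{borel}. A fixed point is \emph{nondegenerate} if $1$ is not an eigenvalue of the derivative.

Consider the fibration
$$\cO=S/H\longrightarrow B=S/HU.$$
Its fibers are copies of $U/(U\cap H)$, so they are contractible. Hence $X$ is the pullback to $\cO$ of the universal cover $\tilde B$ of $B$. The actions of $\hat S$ and $\Delta$ descend to $\tilde B$, and $\Delta$ is the deck group of $\tilde B\to B$.

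\begin{lemma}\label{lem.fiber}
If a regular element $x\in S$ fixes a point of $B$, then it has a nondegenerate fixed point in the fiber of $\cO$ over that point.
\end{lemma}

\begin{proof}
After conjugation, $x\in HU$. A Levi subgroup of $\bH$ is also a Levi subgroup of $\bH\bU$. By Mostow's conjugacy theorem \cite{mostow}, we can conjugate $x$ by an element of $U$ so that $x_s\in\bH$.

Let $\bT$ be a maximal torus of $\bH$ containing $x_s$. By (\ref{eq.central}), $\bH$ contains a Cartan subgroup of $\bS$. The maximal tori of $\bH$ are conjugate in $\bH$. So $\bT$ is maximal in $\bS$, and $Z_{\bS}(\bT)\subset\bH$.

By regularity, $x\in Z_{\bS}(x_s)^0=Z_{\bS}(\bT)$. Thus $x\in H$, and $x$ fixes the base point of $\cO$. The generalized $1$-eigenspace of $x$ in $\Lie\bS$ is $\Lie Z_{\bS}(\bT)$, which lies in $\Lie\bH$. So this fixed point is nondegenerate.
\end{proof}

By Zariski density, we can fix $g_1\in\langle\Gamma_1,g\rangle$ such that $\Ad g_1$ is regular. The next lemma bounds the number of fixed points coming from the coset $\Gamma_1g_1$.

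\begin{lemma}\label{lem.finite}
Let $d\in\Delta$. The elements $x\in\Gamma_1g_1$ such that $d^{-1}x$ has a nondegenerate fixed point in $X$ fall into finitely many conjugacy classes under $\Gamma_1$.
\end{lemma}

\begin{proof}
Since $d$ commutes with $\Gamma_1$, the maps $d^{-1}x$, for $x\in\Gamma_1g_1$, are the lifts of a single analytic diffeomorphism of $M_1$. Its fixed set is a compact analytic set, so it has finitely many isolated points. Two lifts having fixed points over the same point of $M_1$ are conjugate under $\Gamma_1$.
\end{proof}

\subsection{The Levi factor is compact}

An element of $\bL(\RR)$ is \emph{loxodromic} if its hyperbolic component is conjugate to an element of the open Weyl chamber. We use three standard facts \cite[Chapter 6]{bq}.
\begin{itemize}
\item Every Zariski dense subgroup of $\bL(\RR)$ contains a loxodromic element. This is due to Benoist and Labourie \cite{bl}.
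\item A loxodromic element fixes an attracting and a repelling minimal parabolic subgroup. They are opposite, and they depend continuously on the element.
\item If $\bL$ has real rank $\ell\geq1$, there are nontrivial irreducible real representations $\rho_1,\dots,\rho_\ell$ such that an element is loxodromic if and only if it is proximal in each $\rho_i$.
\end{itemize}
Recall that a linear map is \emph{proximal} if it has a single eigenvalue of maximal modulus, and this eigenvalue is simple. We call an element of $\hat S$ loxodromic if its image in $\bL$ is, and we regard the $\rho_i$ as representations of $\hat S$.

\begin{proposition}\label{prop.compact}
The group $\bL(\RR)$ is compact.
\end{proposition}

\begin{proof}
Suppose that $\ell\geq1$. Since $\Gamma_1$ has Zariski dense image in $\bL$, it contains a loxodromic element $\gamma$. Replacing $\gamma$ by a power, we may assume that $\Ad\gamma=\Ad(\exp\eta)$ for some $\eta\in\fs$. Then $\gamma\exp(-\eta)$ is central in $\hat S$. For $\delta,\delta'\in\Gamma_1$, consider the path
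$$x(t)=\exp(t\eta)\,\delta\,\exp(-t\eta)\,\delta'g_1$$
in $\hat S$. For every integer $j$ we have $x(j)=\gamma^j\delta\gamma^{-j}\delta'g_1\in\Gamma_1g_1$.

\medskip
\noindent\emph{Choice of $\delta$ and $\delta'$.}
Let $e^{\lambda_i^\pm}$ be the spectral radius of $\rho_i(\gamma^{\pm1})$. By proximality, $\lambda_i^++\lambda_i^->0$. Moreover, as $t\to+\infty$, the map $e^{-t\lambda_i^\pm}\rho_i(\exp(\pm t\eta))$ converges to a projector $\pi_i^\pm$ of rank one. Hence
$$e^{-t(\lambda_i^++\lambda_i^-)}\rho_i(x(t))\longrightarrow\pi_i^+\rho_i(\delta)\,\pi_i^-\rho_i(\delta'g_1).$$

The limit has rank at most one. Its trace is the product of a matrix coefficient of $\rho_i(\delta)$ and a matrix coefficient of $\rho_i(\delta'g_1)$. By irreducibility, the nonvanishing of this trace is a nonempty Zariski open condition on $\bN\times\bN$. The regularity of $\Ad(\delta\delta'g_1)$ is another such condition. Choose $\delta,\delta'\in\Gamma_1$ satisfying all these conditions.

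The limits are then proximal. So there is $t_0$ such that $x(t)$ is loxodromic for all $t\geq t_0$, and the spectral radius of $\rho_1(x(t))$ tends to infinity.

Furthermore, $\Ad x(j)$ is regular for arbitrarily large integers $j$. Indeed, the Zariski closure of $\{\Ad\gamma^j:j\geq j_0\}$ is a group for every $j_0$, so it contains the identity, and $\Ad x(0)$ is regular.

\medskip
\noindent\emph{A continuous family of fixed points.}
The space of pairs of opposite minimal parabolic subgroups is $R/Z_R(\bA)$. We can therefore choose a continuous path $k(t)$ in $R$, for $t\geq t_0$, such that the image of $x(t)$ in $R$ lies in $k(t)Z_R(\bA)k(t)^{-1}$. By (\ref{eq.central}), $x(t)$ fixes the point $\beta(t)=k(t)HU$ of $B$.

Lift $\beta$ to a continuous path $\tilde\beta$ in $\tilde B$. Then
$$x(t)\tilde\beta(t)=d(t)\tilde\beta(t)$$
for some $d(t)\in\Delta$. By continuity, $d(t)=d$ does not depend on $t$.

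Let $j\geq t_0$ be an integer such that $\Ad x(j)$ is regular. By Lemma \ref{lem.fiber}, $x(j)$ has a nondegenerate fixed point $o\in\cO$ over $\beta(j)$. The point $(o,\tilde\beta(j))$ of $X=\cO\times_B\tilde B$ is then a nondegenerate fixed point of $d^{-1}x(j)$.

These elements $x(j)$ have unbounded spectral radius in $\rho_1$. So they lie in infinitely many conjugacy classes, contradicting Lemma \ref{lem.finite}.
\end{proof}

\subsection{End of the proof}

By Proposition \ref{prop.compact}, $\bA$ is central in $\bR$. So $\bR\subset\bH$ by (\ref{eq.central}), and $B$ is a point. Hence $\Delta$ is trivial, $X=\cO$, and $\Ad$ is injective on $\hat S$. We identify $\hat S$ with $S$.

\begin{proposition}
The group $\bN$ is unipotent.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.fiber}, every regular element of $\Gamma_1g_1$ has a nondegenerate fixed point in $X$. By Lemma \ref{lem.finite}, these elements have only finitely many characteristic polynomials on $\fg$. They are Zariski dense in the irreducible variety $\bN g_1$. So the characteristic polynomial is constant on $\bN g_1$.

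This polynomial depends only on the image in $\bR$, because $\bU$ acts trivially on the composition factors of $\fg$. The image $\tau$ of $g_1$ in $\bR$ is regular, so it lies in a maximal torus $\bT$ of $\bR$. The image $\bN'$ of $\bN$ is a connected normal subgroup of $\bR$. It is thus reductive, with maximal torus $\bT'=(\bT\cap\bN')^0$.

The characteristic polynomial is constant on $\bT'\tau$. So each weight of $\bT$ in $\fg$ takes finitely many values on $\bT'$, and is trivial on $\bT'$. The representation on $\fg$ is faithful, hence $\bT'$ is trivial, and so is $\bN'$. Therefore $\bN\subset\bU$.
\end{proof}

Thus $N=\hat N\simeq\bN(\RR)$ is a simply connected nilpotent group. It acts transitively on $X$ and is normalized by $\Lambda$.

Its subgroup $\Gamma_1=\Gamma\cap N$ is discrete and Zariski dense, hence is a cocompact lattice \cite[Theorem 2.1]{raghunathan}. Since $\Gamma_1$ acts properly on $X$, so does $N$. The stabilizers in $N$ are then compact, hence trivial. This proves assertions (1), (2) and (3) of Theorem \ref{thm.C}.

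Identify $X$ with $N$. The elements of $\Lambda$ normalize the left translations, so they belong to $N\rtimes\operatorname{Aut}(N)$. Thus $M=\Gamma\backslash N$ is an infranilmanifold, and its automorphisms are affine maps.

Finally, suppose that an automorphism $f$ has a hyperbolic periodic point. A lift of some power of $f$ is then an affine map with hyperbolic linear part. It is uniformly hyperbolic for a left-invariant Riemannian metric on $N$, and such a metric descends to $M_1$. So $f$ is Anosov. \qed

\section{Proofs of Theorems \ref{thm.A} and \ref{thm.B}}\label{sec.AB}

We use Katok's theorem that the support of an invariant probability measure with nonzero Lyapunov exponents lies in the closure of the set of hyperbolic periodic points (\cite{katok}; see also \cite[Chapter 15]{bp}).

\begin{proof}[Proof of Theorem \ref{thm.A}]
Katok's theorem gives (1)$\Rightarrow$(2).

Assume (2), and let $\nabla$ and $\mu$ be the invariant connection and volume. Write $\nabla\mu=\theta\otimes\mu$. The $1$-form $\theta$ is $f$-invariant, so it vanishes at every hyperbolic periodic point. Hence $\theta=0$. The pair $(\nabla,\mu)$ is then a weakly complete $P$-connection for $P=\{|\det|=1\}$, and Theorem \ref{thm.C} gives (3).

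Assume (3). The connection on $N$ for which left-invariant vector fields are parallel is preserved by $N\rtimes\operatorname{Aut}(N)$. Its geodesics are the left translates of one-parameter subgroups, so it is complete. This gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Take $P=\operatorname{O}(p,q)$ and the Levi-Civita connection. The lightlike vectors span $\RR^{p,q}$, and so do the timelike vectors and the spacelike vectors. So this connection is weakly complete.

Apply Katok's theorem to the normalized restriction of the volume to the set where the exponents of $f$ are nonzero. It shows that $F$ is dense in the smooth case, and that $\overline F$ has positive volume in the analytic case. Theorem \ref{thm.C} applies.
\end{proof}

\begin{remark}\label{rk.bl}
Let $f$ be an Anosov diffeomorphism preserving a smooth volume and a connection, with smooth distributions $E^s$ and $E^u$. Its periodic points are dense. Projecting the connection onto $E^s$ and $E^u$ gives an invariant connection for which both are parallel. The volume is parallel too, by the argument above.

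A geodesic tangent to $E^s$ or $E^u$ is complete, because an iterate of $f$ or $f^{-1}$ makes its initial vector arbitrarily short. We obtain a weakly complete $P$-connection, where $P$ is the group of block diagonal matrices with $|\det|=1$.
\end{remark}

\section{Annex: proof of Lemma \ref{lem.zero}}

We work over $\mathbb C$. Let $\bG$ be the Zariski closure of $\Int(\fs)$, and let $\bG_\varphi$ be the stabilizer of $\varphi$.

The hypothesis on $a$ gives $\fs=[\fs,\fs]+\fh$. Since $\ad[\fs,\fs]$ is algebraic, $\bG$ is the product of the corresponding normal subgroup and the Zariski closure of the group generated by $\exp(\ad\fh)$. The second factor fixes $\varphi$. Hence $\Lie\bG/\Lie\bG_\varphi$ is a quotient of $(\fs/\fh)\otimes\mathbb C$, and $\ad a$ acts injectively on it.

Choose a maximal torus $\bT$ of $\bG$ whose Lie algebra contains $\ad a$. Then $\Lie\bT$ commutes with $\ad a$, so it lies in $\Lie\bG_\varphi$. Thus $\bT$ fixes $\varphi$.

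Let $V$ be an irreducible quotient of the $\bG$-module generated by $\varphi$. The image $\bar\varphi\in V$ is nonzero and has weight zero. The unipotent radical of $\bG$ acts trivially on $V$, so $\bG$ acts through a reductive group. Give $V$ a Hermitian norm invariant under a maximal compact subgroup of this group containing the compact part of the image of $\bT$. The weight spaces are then orthogonal.

The Lie algebra of $\bT$ kills $\bar\varphi$, and root vectors send it to spaces of nonzero weight. So $\bar\varphi$ is a critical point of the norm on its orbit. By the theorem of Kempf and Ness \cite{kempfness}, it has minimal norm in this orbit. The orbit of $\bar\varphi$ therefore stays away from $0$, and so does the orbit of $\varphi$. \qed

\end{document}
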